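\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}\def\E{\mathbb{E}}
\def\HH{\mathcal{H}}\def\LL{\mathcal{L}}\def\TT{\mathcal{T}}
\newcommand{\st}[1]{\par\vspace{4mm}\noindent\textbf{#1}}
\title{Pr\'ekopa's theorem to all orders\\ and Dirichlet random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle

\begin{abstract}
A smooth positive function $f$ on $\R^d$ is log-concave when its Jensen polynomials
$$c\mapsto (c+\partial_v)^Nf(x)$$
have only real roots for $N=2$. We show that for every $N$ this property, together with a sharp vanishing condition at the boundary of the support, is inherited by marginals and convolutions. Pr\'ekopa's theorem is thus the first member of an infinite family. We also prove the two discrete counterparts. The Lorentzian polynomials whose derivatives of degree $N$ are stable are closed under products and nonnegative linear substitutions. The Tur\'an inequalities of order $N$, imposed at all shifts, are preserved by convolution. As applications we obtain shape theorems and moment inequalities for Dirichlet random walks whose laws have no known closed form, and we show that the Tracy--Widom law of parameter $\beta\geq1$ has the property for $N\leq\beta+2$.

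\vspace{4mm}\noindent\textsc{Keywords:} log-concavity, Jensen polynomials, hyperbolic polynomials, Lorentzian polynomials, Tur\'an inequalities, Dirichlet distribution.

\vspace{4mm}\noindent\textsc{AMS classification}: 26B25, 26C10, 60E15, 05A20.
\end{abstract}

\section{Introduction}
Let $f$ be a smooth positive function on $\R^d$. Our subject is the condition that the Jensen polynomial
\begin{equation}\label{JEN}
c\mapsto (c+\partial_v)^Nf(x)=\sum_{j=0}^N\binom Nj\,\partial_v^jf(x)\,c^{N-j}
\end{equation}
has only real roots for all $x,v\in\R^d$. As a form in $(c,v)$ it is then hyperbolic in the sense of G\aa rding (1959), and we say that $f$ is \textit{hyperbolic of order} $N$. The condition gets stronger as $N$ grows. Order 2 is log-concavity. Order 3 means that $-\log f$ is self-concordant in the sense of Nesterov and Nemirovskii (1994). Our main result is that, for each $N$, hyperbolicity of order $N$ survives the integration of any number of variables. For $N=2$ this is the theorem of Pr\'ekopa (1973).

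The question comes from Dirichlet random walks, that is, barycenters $X_1\Theta_1+\cdots+X_n\Theta_n$ with Dirichlet weights. Letac and Piccioni (2014), following Le Ca\"er (2010), compute their laws for special parameters. The typical answer is a hyperuniform density $C(1-\|x\|^2)_+^a$, which is hyperbolic of order $N$ as soon as $a\geq N-2$. For general parameters one cannot expect a formula, but one can ask whether such a property persists. Since the density of a walk is a marginal, this calls for a theorem on marginals.

The convexity on which the usual proofs of Pr\'ekopa's theorem rest has no evident substitute here. Instead we integrate a suitable complex weight against $f$ over half-planes. The hypothesis makes this integral a local homeomorphism from the space of lines to $\mathbb{C}$, and a local-to-global argument shows that the integral over the whole plane cannot vanish. Lines carrying an affine weight are familiar from the localization lemma of Lov\'asz and Simonovits (1993). That lemma cuts lines into segments, which destroys our hypothesis when $N\geq3$. The local-to-global step is in the spirit of the convexity theorem of Tietze (1928).

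For sequences, real-rootedness of the Jensen polynomials of degree $N$ is known as the Tur\'an inequalities of order $N$. They have been established for many particular sequences at large shifts, see Griffin \textit{et al} (2019). Their behaviour under convolution is classical for $N=2$, by Hoggar (1974), Walkup (1976) and Liggett (1997). For higher order the question is raised by Banerjee, Bringmann and Kane (2025, Remark 1.2). For polynomials in several variables, two levels are known. One is formed by the stable polynomials, see Borcea and Br\"and\'en (2009). The other is formed by the Lorentzian polynomials of Br\"and\'en and Huh (2020), which also appear in Gurvits (2009) and in Anari, Oveis Gharan and Vinzant (2021). We show that they are the two ends, $N=\infty$ and $N=2$, of a chain of classes with the same basic closure properties.

Section 2 proves the theorem on marginals (Theorem 1). Section 3 interprets the condition in terms of bell shape and gives the basic examples. Section 4 treats polynomials (Theorem 7) and Section 5 treats sequences (Theorem 9). These two sections do not use Theorem 1. Section 6 returns to Dirichlet random walks, and Section 7 deals with weak limits and random matrices.

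\section{Marginals}
In Sections 2 and 3 we fix $N\geq3$. The zero polynomial counts as real-rooted. For a function $h$ of one variable we write $J_Nh(u;c)=(\partial_u+c)^Nh(u)$, and $\gamma_t$ is the centered Gaussian density of variance $t$.

\st{Definition.} A function $h\geq0$ on $\R$ is \textit{regular} if it is of class $C^{N-2}$ on $\R$, the set $I=\{h>0\}$ is an interval, $h$ is of class $C^N$ on $I$, and $J_Nh(u;\cdot)$ is real-rooted for all $u\in I$. We denote by $\HH_N(\R)$ the closure of the set of regular functions under locally uniform convergence. A continuous function $f$ on $\R^d$ is \textit{hyperbolic of order} $N$, written $f\in\HH_N(\R^d)$, if $u\mapsto f(x+uv)$ belongs to $\HH_N(\R)$ for all $x,v\in\R^d$.

\vspace{4mm}\noindent For smooth positive functions this is exactly the condition of the Introduction, by Proposition 5 below. The requirement at the ends of $I$ is discussed after Proposition 6.

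\st{Theorem 1.} Let $f\in\HH_N(\R^{d+k})$ be integrable. Then
$$F(x)=\int_{\R^k}f(x,y)\,dy$$
belongs to $\HH_N(\R^d)$. Consequently the probability densities which are hyperbolic of order $N$ are closed under images by surjective affine maps and under convolution.

\vspace{4mm}\noindent We begin with some elementary remarks. One has
\begin{equation}\label{ID}
\partial_cJ_Nh=NJ_{N-1}h,\qquad J_Nh=(\partial_u+c)J_{N-1}h,\qquad
J_N(gh)=\sum_{j=0}^N\frac{g^{(j)}}{j!}\,\partial_c^jJ_Nh .
\end{equation}
By the first identity and Rolle's theorem, $J_2h$ is real-rooted when $J_Nh$ is. Hence the elements of $\HH_N$ are log-concave. Walsh's theorem says that if $P$ and $R$ are real-rooted of degree $N$, then so is $\sum_jP^{(N-j)}(0)R^{(j)}(c)$ (Rahman and Schmeisser (2002), Chapter 5). With the third identity it shows that products of regular functions are regular.

Thus $\HH_N$ is closed under products, affine substitutions and locally uniform limits. It contains $e^{cu}$, the Gaussian densities (whose Jensen polynomials are Hermite polynomials), and the cutoff $\chi_R(u)=(1-u^2/R^2)_+^N$, which is a product of affine functions on its support.

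We also use Descartes' rule for the Gaussian kernel (see Karlin (1968)):
\begin{itemize}\item[(D)] if $g\in L^1(\R)$ is nonzero and has at most $n$ sign changes, then $g*\gamma_t$ has at most $n$ real zeros, counted with multiplicity.\end{itemize}
The proof of Theorem 1 rests on three lemmas. The first two turn hyperbolicity into the nonvanishing of certain integrals.

\st{Lemma 2.} Let $h\in\HH_N(\R)$ be nonzero with compact support, let $\ell$ be a nonzero real affine function, and put $w_t=(\ell h)*\gamma_t$. Then $w_t^{(j)}$ has at most $j+\deg\ell$ sign changes for $j\leq N-1$, and all real zeros of $w_t^{(N-1)}$ are simple.

\st{Proof of Lemma 2.} Suppose first that $h$ is regular and that $A=J_Nh(u;\cdot)$ has simple roots for all $u\in I$. Put $g=\ell h$. By (\ref{ID}) we have $J_Ng=\ell(u)A+\ell'A'$. This polynomial has degree at least $N-1$, and its roots are real and simple because those of $A$ and $A'$ strictly interlace. By Rolle's theorem, for $0\leq i\leq N-2$ the polynomial
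$$B(c)=J_{i+2}g(u;c)=g^{(i+2)}+(i+2)g^{(i+1)}c+\binom{i+2}{2}g^{(i)}c^2+\cdots$$
is nonconstant with simple real roots. Such a polynomial satisfies $BB''<0$ at each zero of $B'$. Therefore, on $I$,
$$g^{(i+1)}(u)=0\ \Longrightarrow\ g^{(i)}(u)\,g^{(i+2)}(u)<0 .$$
So the zeros of $g^{(i+1)}$ in $I$ are simple, and $g^{(i)}$ has opposite signs at two consecutive ones. Hence $g^{(i+1)}$ has at most one more zero in $I$ than $g^{(i)}$. By induction $g^{(j)}$ has at most $j+\deg\ell$ zeros in $I$ for $j\leq N-1$.

In particular $g^{(N-2)}$ is piecewise monotone. It is also continuous on $\R$ and $C^1$ on $I$, so it is absolutely continuous. Thus $w_t^{(j)}=g^{(j)}*\gamma_t$ for $j\leq N-1$, and (D) gives the bound on sign changes.

In general, $h$ is a limit of regular functions $h_n$. The case just treated applies to $e^{-\epsilon u^2}\chi_Rh_n$. Indeed, by (\ref{ID}), multiplication by $e^{-\epsilon u^2}$ acts on Jensen polynomials as $e^{-\epsilon\partial_c^2}$, up to a translation and a positive factor, and it is classical that this operator makes the roots of a real-rooted polynomial real and simple. Let $n\to\infty$, then $\epsilon\to0$ and $R\to\infty$. A pointwise limit cannot gain sign changes, so the bound holds for $h$.

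Finally $w_t^{(N-1)}=w_{t/2}^{(N-1)}*\gamma_{t/2}$ has at most $N$ zeros with multiplicity, by (D). It is nonzero and orthogonal to the polynomials of degree $\leq N-2$, so it changes sign at least $N-1$ times. A multiple zero would bring the count with multiplicity to at least $N+1$. $\square$

\st{Lemma 3.} Let $h\geq0$ be continuous and nonzero, with compact support. Suppose that for all $c\in\R$ and $t>0$ the real zeros of $((e^{cu}h)*\gamma_t)^{(N-1)}$ are simple. Then $h*\gamma_t$ is regular for all $t>0$, and $h\in\HH_N(\R)$.

\st{Proof of Lemma 3.} Completing the square gives
$$e^{cu}J_{N-1}(h*\gamma_t)(u;c)=e^{c^2t/2}\,\big((e^{c\,\cdot}h)*\gamma_t\big)^{(N-1)}(u-ct).$$
By (\ref{ID}), a multiple real root of $A_{u,t}=J_N(h*\gamma_t)(u;\cdot)$ would give $J_{N-1}=\partial_uJ_{N-1}=0$, which the hypothesis forbids. The degree of $A_{u,t}$ is always $N$. So the set of $(u,t)\in\R\times(0,\infty)$ for which $A_{u,t}$ is real-rooted is both closed and open. It is not empty, because as $t\to\infty$
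$$t^{(N+1)/2}A_{0,t}(c/\sqrt t)\to(2\pi)^{-1/2}He_N(c)\int h,$$
and the monic Hermite polynomial $He_N$ has $N$ simple real roots. Hence $h*\gamma_t$ is regular for all $t$. It tends to $h$ uniformly as $t\to0$. $\square$

\vspace{4mm}\noindent The third lemma passes from lines to the plane. It makes no reference to $N$.

\st{Lemma 4.} Let $f\geq0$ be continuous on $\R^2$, with $\Omega=\{f>0\}$ nonempty, bounded and convex. Let $\varphi:\R\to\mathbb{C}$ be $C^1$ with $\mathrm{Im}(\bar\varphi\varphi')>0$. Suppose that
\begin{equation}\label{NL}\int\varphi(u)\,\ell(u)\,f(u,x+\tau u)\,du\neq0\end{equation}
for every line $v=x+\tau u$ which meets $\Omega$ and every nonzero real affine function $\ell$. Then
$$Z=\iint\varphi(u)f(u,v)\,du\,dv\neq0 .$$

\st{Proof of Lemma 4.} Consider the half-planes $H(\theta,s)=\{u\cos\theta+v\sin\theta<s\}$ and put
$$\Psi(\theta,s)=\iint_{H(\theta,s)}\varphi(u)f(u,v)\,du\,dv .$$
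Parametrize the boundary line by $(u,v)=(s\cos\theta-r\sin\theta,\ s\sin\theta+r\cos\theta)$. Then $\Psi$ is $C^1$ on $\R^2$, with
\begin{equation}\label{DER}\partial_s\Psi=\int\varphi f\,dr,\qquad\partial_\theta\Psi=-\int r\,\varphi f\,dr .\end{equation}
This is clear for smooth $f$ and follows in general by uniform approximation.

Let $s_-(\theta)<s_+(\theta)$ be the extreme values of $u\cos\theta+v\sin\theta$ on $\overline\Omega$. The set
$$\Lambda=\{(\theta,s):\ 0\leq\theta\leq\pi,\ s_-(\theta)\leq s\leq s_+(\theta)\}$$
is homeomorphic to a square. Call $S_\pm$ its two sides $s=s_\pm(\theta)$. We have $\Psi=0$ on $S_-$ and $\Psi=Z$ on $S_+$. The points of $\Lambda'=\Lambda\setminus(S_-\cup S_+)$ are those whose line meets $\Omega$.

\vspace{2mm}\noindent\textsc{Step 1.} \textit{Every $p\in\Lambda'$ has a neighbourhood $U_p$ in $\Lambda$ which $\Psi$ maps homeomorphically onto a convex set.}

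If $0<\theta<\pi$, then $r$ is a nonconstant affine function of $u$ along the line. By (\ref{NL}) the two derivatives (\ref{DER}) are linearly independent over $\R$. So $\Psi$ is a local diffeomorphism, and the claim holds.

Now let $p=(0,s_0)$. Multiplying $\varphi$ by a constant, assume that $\varphi(s_0)>0$. Write $\Psi=\xi+i\eta$ and $\Psi(p)=\xi_0+i\eta_0$. We have $\partial_s\Psi(0,s)=\varphi(s)\int f(s,v)dv$, so $\partial_s\xi(p)>0$. We may therefore use $(\theta,\xi)\in[0,\delta]\times[\xi_0-\delta,\xi_0+\delta]$ as coordinates on a neighbourhood of $p$ in $\Lambda'$. In these coordinates $\partial_\theta\eta\neq0$ for $\theta>0$, by the previous case, so $\partial_\theta\eta$ has a constant sign there.

To find this sign, note that $\mathrm{Im}\,\varphi(u)$ has the sign of $u-s_0$ near $s_0$. For $(\theta,s)$ close to $p$, the half-planes $H(\theta,s)$ and $\{u<s_0\}$ differ inside $\Omega$ only at points where $u$ is close to $s_0$. Hence
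$$\eta-\eta_0=\iint\big(\mathbf 1_{H(\theta,s)}-\mathbf 1_{\{u<s_0\}}\big)\,\mathrm{Im}\,\varphi(u)\,f(u,v)\,du\,dv\geq0 .$$
Taking $\xi=\xi_0$ we see that the sign is positive. Thus $\Psi$ maps the coordinate rectangle homeomorphically onto
$$\{\xi+i\eta:\ |\xi-\xi_0|\leq\delta,\ \eta(0,\xi)\leq\eta\leq\eta(\delta,\xi)\}.$$
The function $\xi\mapsto\eta(0,\xi)$ is convex, since its slope $\mathrm{Im}\,\varphi(s)/\mathrm{Re}\,\varphi(s)$ increases. So the intersection of this image with a small disc centered at $\Psi(p)$ is convex, and we take its preimage in the rectangle as $U_p$.

The case $\theta=\pi$ reduces to $\theta=0$ on replacing $f(u,v)$ by $f(-u,v)$ and $\varphi(u)$ by $\overline{\varphi(-u)}$.

\vspace{2mm}\noindent\textsc{Step 2.} Suppose that $Z=0$, so that $\Psi$ vanishes on $S_-\cup S_+$. Let $\lambda$ be the infimum of the numbers $\mu$ such that $S_-$ and $S_+$ lie in the same component $K_\mu$ of $\{|\Psi|\leq\mu\}\subset\Lambda$. The decreasing intersection $K=\bigcap_{\mu>\lambda}K_\mu$ is compact and connected. It contains both sides, hence meets $\Lambda'$, and $|\Psi|\leq\lambda$ on $K$. Put $O=\{|\Psi|<\lambda\}$.

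Let $p\in K\cap\Lambda'$ with $|\Psi(p)|=\lambda$. Since $p$ is not isolated in $K$, there is $p'\neq p$ in $K\cap U_p$. The open segment between the distinct points $\Psi(p)$ and $\Psi(p')$ lies in $\Psi(U_p)$ and in the disc $\{|z|<\lambda\}$. This rules out $\lambda=0$, and it shows that $p\in\overline O$. Moreover $U_p\cap O$ is connected, being homeomorphic to the intersection of two convex sets.

Let $C$ be the component of $O$ containing $S_-$, and let $C'=O\setminus C$. Both are open in $\Lambda$. We have $S_+\subset C'$, for otherwise a path in $C$ would join the two sides with $\max|\Psi|<\lambda$. By the previous paragraph, each point of $K\setminus O$ lies in exactly one of $\overline C$ and $\overline{C'}$. The same is clearly true of each point of $K\cap O$. So $K$ is the disjoint union of two nonempty closed sets, a contradiction. $\square$

\st{Proof of Theorem 1.} Suppose first that $d=k=1$ and that $f$ is nonzero with compact support. Take
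$$\varphi=(He_{N-1}+iHe_N)\,\gamma_1 .$$
Then $\mathrm{Im}(\bar\varphi\varphi')=(He_{N-1}He_N'-He_{N-1}'He_N)\gamma_1^2>0$ by the Christoffel--Darboux formula. For every real integrable $g$,
$$\int\varphi g=(g*\gamma_1)^{(N-1)}(0)+i\,(g*\gamma_1)^{(N)}(0).$$
Lemma 2, applied to $h(u)=f(u,x+\tau u)$, therefore gives (\ref{NL}). The set $\Omega$ is convex by log-concavity. Lemma 4 yields $\int\varphi F\neq0$, which means that $0$ is not a multiple zero of $(F*\gamma_1)^{(N-1)}$. The same holds with $f$ replaced by $e^{cu}f(u_0+\sqrt t\,u,v)$, for all $c$, $u_0$ and $t>0$. So $F$ satisfies the hypothesis of Lemma 3, and $F\in\HH_N(\R)$.

In the general case we may assume $k=1$, by induction. A continuous integrable log-concave function satisfies $f(z)\leq Ce^{-\epsilon\|z\|}$, so $F$ is continuous and integrable. Fix $x,a\in\R^d$ and apply the first case to $\chi_R(u)\chi_R(v)f(x+ua,v)$. As $R\to\infty$ its marginal converges locally uniformly to $u\mapsto F(x+ua)$, which therefore belongs to $\HH_N(\R)$.

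The image of a density by a surjective affine map is a marginal in suitable affine coordinates, and $f*g$ is a marginal of $f(x-y)g(y)$. $\square$

\section{Bell shape and examples}
A density on $\R$ is log-concave when all its exponential tilts are unimodal. For order $N$, unimodality is replaced by bell shape up to the derivative of order $N-1$. The use of Gaussian smoothing to define bell shape without differentiability is borrowed from Kwa\'snicki (2020).

\st{Proposition 5.}
\begin{enumerate}
\item If $f\in\HH_N(\R^d)$ is $C^N$ near $x$, then (\ref{JEN}) is real-rooted for all $v$.
\item If $h\in\HH_N(\R)$ is nonzero, integrable and $C^j$, with $j\leq N-1$, then $h^{(j)}$ has exactly $j$ sign changes.
\item A nonzero continuous $h\geq0$ with compact support belongs to $\HH_N(\R)$ if and only if $((e^{cu}h)*\gamma_t)^{(N-1)}$ has exactly $N-1$ sign changes for all $c\in\R$ and $t>0$.
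\end{enumerate}

\st{Proof.} For $h\in\HH_N(\R)$, Lemmas 2 and 3 show that $(\chi_Rh)*\gamma_t$ is regular and that its derivative of order $j\leq N-1$ has at most $j$ sign changes. Letting $t\to0$ and $R\to\infty$ gives Statement 1 and the upper bound in Statement 2. The derivatives of $h$ of order less than $j$ are then monotone near $\pm\infty$, so they tend to $0$ there, and Rolle's theorem gives the lower bound.

In Statement 3, necessity follows from Theorem 1 and Statement 2. Conversely, (D) shows that the function in question has at most $N-1$ zeros with multiplicity. They are therefore simple, and Lemma 3 applies. $\square$

\vspace{4mm}\noindent For the examples we need a classical fact on Laguerre and Jacobi polynomials (Szeg\H o (1975), Sections 6.72 and 6.73):
\begin{itemize}\item[(O)] $L_M^{(\beta)}$ and $P_M^{(\alpha,\beta)}$ are real-rooted for $\alpha>-1$ and $\beta\geq-2$.\end{itemize}
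Indeed, for $\beta>-2$ they are orthogonal to the polynomials of degree $\leq M-2$ for the weight in which $\beta$ is replaced by $\beta+1$. So at least $M-1$ of their roots are real, and hence all are.

\st{Proposition 6.} For $a>0$, the function $u_+^a$ belongs to $\HH_N(\R)$ if and only if $a\geq N-2$. If $p$ is a hyperbolic polynomial, positive on its open hyperbolicity cone $\Gamma\subset\R^d$, then $p^a\mathbf 1_\Gamma\in\HH_N(\R^d)$ for $a\geq N-2$.

\st{Proof.} For $u>0$ we have $J_N(u^a)=N!\,u^{a-N}L_N^{(a-N)}(-cu)$. By (O), $u_+^a$ is regular for $a>N-2$, and the case $a=N-2$ is a limit. On a line which meets $\Gamma$ the polynomial $p$ is real-rooted (G\aa rding (1959)). So the restriction of $p^a\mathbf 1_\Gamma$ to this line is a product of functions $\ell_+^a$ with $\ell$ affine.

Conversely, suppose that $u_+^a\in\HH_N(\R)$ with $j=\lfloor a\rfloor\leq N-3$, and put $w=u_+^a*\gamma_1$. Since $(\chi_Ru_+^a)*\gamma_1$ is regular, $J_Nw$ is real-rooted. The polynomial $J_{N-1}(w')=J_Nw-\frac cN\partial_cJ_Nw$ is a polar derivative of $J_Nw$, so it is real-rooted too. By iteration $J_3(w^{(j)})$ is real-rooted. With $\phi=-\log w^{(j)}$ this reads $(\phi''')^2\leq4(\phi'')^3$. But $w^{(j)}$ is proportional to $(u^b\mathbf 1_{u>0})*\gamma_1$ with $b=a-j\in[0,1)$. As $u\to+\infty$, the ratio $(\phi''')^2/(\phi'')^3$ tends to $4/b>4$ if $b>0$, and to $+\infty$ if $b=0$. $\square$

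\st{Comment.} If $a$ is an integer, the Jensen polynomials of $u^a$ of all degrees are real-rooted on $(0,\infty)$. The proof shows that for $a\leq N-3$ this fails in degree $N$ after convolution with a Gaussian. So in the definition of a regular function one cannot replace $C^{N-2}(\R)$ by a condition which admits $u_+^{N-3}$.

\section{Between Lorentzian and stable polynomials}
In Sections 4 and 5 we allow $N\geq2$. In this section polynomials are homogeneous with nonnegative coefficients. Such a polynomial is \textit{stable} if it is zero or does not vanish when all its variables lie in the open upper half-plane. Equivalently, $t\mapsto f(x+t\mathbf 1)$ is real-rooted for all real $x$, where $\mathbf 1=(1,\ldots,1)$.

The \textit{polarization} $\Pi_\kappa$ in a variable $x$ of degree $\leq\kappa$ replaces $x^a$ by $e_a(x_1,\ldots,x_\kappa)/\binom\kappa a$, where $e_a$ is the elementary symmetric polynomial. We use the following facts from Br\"and\'en and Huh (2020, Sections 2 and 3) and Borcea and Br\"and\'en (2009).
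\begin{itemize}
\item The stable polynomials and the Lorentzian polynomials are each closed under products, polarization, derivatives $\partial_v$ with $v\geq0$, and substitutions $f(Ax)$ where $A$ has nonnegative entries.
\item Stable polynomials are Lorentzian, and the converse holds in degree $\leq2$.
\item The Hessian of a nonzero Lorentzian polynomial of degree $\geq2$ has exactly one positive eigenvalue at each point of the open positive orthant.
\item $\sum_ka_k\frac{x^ky^{n-k}}{k!(n-k)!}$ is Lorentzian if and only if $(a_k)$ is log-concave without internal zeros.
\end{itemize}

\st{Definition.} $\LL_N$ is the set of Lorentzian polynomials $f$ such that every partial derivative $\partial^\alpha f$ of degree $\leq N$ is stable.

\vspace{4mm}\noindent Thus $\LL_2$ is the class of Lorentzian polynomials and $\bigcap_N\LL_N$ is the class of stable ones. The inclusions $\LL_{N+1}\subset\LL_N$ are strict. To see this, take a binary form of degree $N+1$ with negative roots, one double and the others simple. Its two partial derivatives have simple real roots, so a small perturbation which makes the double root nonreal lies in $\LL_N\setminus\LL_{N+1}$.

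\st{Theorem 7.} The class $\LL_N$ is closed under the following operations.
\begin{enumerate}
\item Derivatives $\partial_v$ with $v\geq0$, and substitutions $f(Ax)$ where $A$ has nonnegative entries.
\item Products.
\item For polynomials of degree $\leq\kappa$ in each of two variables $x$ and $u$, the linear map which leaves the other variables unchanged and sends
\begin{equation}\label{MER}\frac{x^a}{a!}\,\frac{u^b}{b!}\ \mapsto\ \frac{x^{a+b-\kappa}}{(a+b-\kappa)!},\end{equation}
the image being $0$ if $a+b<\kappa$.
\end{enumerate}

\noindent The map (\ref{MER}) adds up the normalized coefficients along the lines where $a+b$ is constant, so Statement 3 is a discrete theorem on marginals. Everything follows from the next lemma. Its proof uses the principle, found for instance in Chudnovsky and Seymour (2007), that common interlacing can be checked on pairs.

\st{Lemma 8.} Let $f$ be Lorentzian of degree $N+1$, and suppose that all the $f_i=\partial_if$ are stable. Then $\partial_vf$ is stable for all $v\geq0$.

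\st{Proof of Lemma 8.} Ignore the indices with $f_i=0$. Fix a real vector $x$. The polynomial $p_i(t)=f_i(x+t\mathbf 1)$ has degree $N$, a positive leading coefficient and real roots $r_{i,1}\leq\cdots\leq r_{i,N}$. We claim that
\begin{equation}\label{INT}r_{i,k}\leq r_{j,k+1}\qquad\mbox{for all } i\neq j \mbox{ and } k<N.\end{equation}

Suppose that $f_{ij}=\partial_i\partial_jf\neq0$. Since $f_i$ is stable, $\mathrm{Im}(f_{ij}/f_i)\leq0$ when all variables lie in the upper half-plane. So the $N-1$ roots of $f_{ij}(x+t\mathbf 1)$ interlace those of $p_i$. By symmetry they also interlace those of $p_j$. The $k$th of them thus lies between $r_{i,k}$ and $r_{j,k+1}$, which gives (\ref{INT}).

Suppose that $f_{ij}=0$. Let $H$ be the Hessian of $f$ at a point $w$ of the open orthant, and put $z=f_j(w)e_i-f_i(w)e_j$, where $(e_i)$ is the canonical basis. Euler's identity $Hw=N\nabla f(w)$ gives $w^THw>0$ and $z^THw=0$. Since $H$ has only one positive eigenvalue, it is negative semidefinite on the $H$-orthogonal complement of $w$. On the other hand
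$$z^THz=f_j^2f_{ii}+f_i^2f_{jj}\geq0 .$$
Hence $Hz=0$, that is, $f_j\nabla f_i=f_i\nabla f_j$ at $w$. As $w$ is arbitrary, $f_i$ and $f_j$ are proportional, and (\ref{INT}) holds again.

Put $s_k=\max_ir_{i,k}$ and $q(t)=\prod_{k<N}(t-s_k)$. By (\ref{INT}) the roots of $q$ interlace those of every $p_i$, so $\mathrm{Im}(p_i/q)>0$ in the upper half-plane. A nonzero combination $\sum v_ip_i$ with $v_i\geq0$ therefore has no root there, and it is real-rooted. $\square$

\st{Proof of Theorem 7.} All the operations used below preserve the Lorentzian class, so only the stability of derivatives has to be checked.

Let $f\in\LL_N$ have degree $m$. If $m\leq N$, then $f$ and $\partial_vf$ are stable. Otherwise Lemma 8, applied to $\partial^\alpha f$ with $|\alpha|=m-N-1$, shows that the derivatives of degree $N$ of $\partial_vf$ are stable. So $\partial_vf\in\LL_N$. A partial derivative of $f(Ax)$ has the form $(\partial_{v_1}\cdots\partial_{v_r}f)(Ax)$, where the $v_i$ are columns of $A$. This proves Statement 1.

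A derivative of $f(x)g(y)$ of degree $\leq N$ is a product $\partial^\alpha f(x)\,\partial^\beta g(y)$ whose factors have degree $\leq N$, so it is stable. Setting $y=x$ gives Statement 2.

Statement 3 now follows by the polarization argument which is standard for the stable and Lorentzian classes. We have $\partial_{x_\kappa}\Pi_\kappa f=\kappa^{-1}\Pi_{\kappa-1}\partial_xf$. So each derivative of $\Pi_\kappa f$ is a multiple of a polarization of a derivative of $f$, and polarization preserves $\LL_N$. Polarize in $x$ and in $u$, apply $\prod_{i=1}^\kappa(\partial_{x_i}+\partial_{u_i})$, and set $x_i=x$, $u_i=0$. By Statement 1 the result is in $\LL_N$. In the image of $x^au^b$, only the $\binom\kappa b$ terms with exactly $b$ derivatives in the $u_i$ survive. This image is
$$\binom{b}{a+b-\kappa}\binom\kappa a^{-1}x^{a+b-\kappa}=\frac{a!\,b!}{\kappa!}\,\frac{x^{a+b-\kappa}}{(a+b-\kappa)!},$$
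which is (\ref{MER}) up to the factor $1/\kappa!$. $\square$

\section{Convolution of sequences}
All sequences $a=(a_k)_{k\geq0}$ are nonnegative without internal zeros, and we put $a_k=0$ for $k<0$. The Jensen polynomial of degree $N$ and shift $m$ is
$$J_{N,m}a(x)=\sum_{j=0}^N\binom Nj a_{m+j}\,x^j .$$
We write $a\in\TT_N^+$ if it is real-rooted for all $m\geq0$, and $a\in\TT_N$ if it is real-rooted for all $m\in\mathbb{Z}$. The negative shifts play the role of the boundary condition of Section 2. Up to a factor, $J_{N-1,m}a$ and $J_{N-1,m+1}a$ are the partial derivatives of the homogenization of $J_{N,m}a$. So both classes decrease as $N$ grows, and for $N=2$ both consist of the log-concave sequences.

\st{Theorem 9.}
\begin{enumerate}
\item If $a,b\in\TT_N$, then $\big(\sum_ka_kb_{r-k}\big)_{r\geq0}\in\TT_N$.
\item If $a,b\in\TT_N^+$, then $\big(\sum_k\binom rka_kb_{r-k}\big)_{r\geq0}\in\TT_N^+$.
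\end{enumerate}

\st{Lemma 10.} If $a\in\TT_N$ and $b\in\TT_N^+$, then $(a_kb_k)\in\TT_N$.

\st{Proof of Lemma 10.} By the Schur--Szeg\H o theorem, if $\sum\binom Mj\alpha_jx^j$ and $\sum\binom Mj\beta_jx^j$ are real-rooted with nonnegative coefficients, then so is $\sum\binom Mj\alpha_j\beta_jx^j$ (Rahman and Schmeisser (2002), Chapter 5). With $M=N$ this settles the shifts $m\geq0$. For $m=M-N$ with $0\leq M<N$, apply it in degree $M$ to $x^{M-N}J_{N,m}a$ and $J_{M,0}b$. $\square$

\st{Proof of Theorem 9.} The supports of both convolutions are sums of intervals, so there are no internal zeros. Observe that the derivatives of degree $N$ of $\sum_{k=0}^na_k\frac{x^ky^{n-k}}{k!(n-k)!}$ are the homogenizations of $J_{N,m}a/N!$ for $0\leq m\leq n-N$. So, for $n\geq N$, this form is in $\LL_N$ exactly when these Jensen polynomials are real-rooted.

For Statement 1, suppose first that $a$ and $b$ vanish beyond $n$. By the observation, for any $M\geq N$ we have $a\in\TT_N$ if and only if
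$$P^{a}_{n,M}(x,y)=\sum_{k=0}^na_k\,\frac{x^{M+k}}{(M+k)!}\,\frac{y^{M+n-k}}{(M+n-k)!}\ \in\ \LL_N .$$
Take $M=n+N$ and $\kappa=M+n$. Apply (\ref{MER}) to the product $P^a_{n,M}(x,y)P^b_{n,M}(u,v)$, first in $(x,u)$ and then in $(y,v)$. The term with coefficient $a_jb_k$ acquires the exponents $N+j+k$ and $N+2n-j-k$. The result is therefore $P^{a*b}_{2n,N}$, and it lies in $\LL_N$ by Theorem 7.

For infinite sequences, multiply $a_k$ and $b_k$ by $n(n-1)\cdots(n-k+1)/n^k$ and let $n\to\infty$. This multiplier is in $\TT_N^+$. Indeed its nonzero Jensen polynomials are, after reversal and scaling, those of the functions $u^{n-m}$ at $u=1$, which are real-rooted by Walsh's theorem. So Lemma 10 reduces the statement to the finite case.

For Statement 2, the forms $\sum\binom nka_kx^ky^{n-k}$ and $\sum\binom nkb_kx^ky^{n-k}$ are in $\LL_N$. Hence so is their product $\sum\binom{2n}rc_r^{(n)}x^ry^{2n-r}$, where
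$$c_r^{(n)}=\binom{2n}r^{-1}\sum_k\binom nk\binom n{r-k}a_kb_{r-k}\ \longrightarrow\ 2^{-r}\sum_k\binom rka_kb_{r-k}\qquad(n\to\infty).$$
Real-rootedness passes to the limit and is not affected by the factor $2^{-r}$. $\square$

\st{Comment.} One cannot replace $\TT_N$ by $\TT_N^+$ in Statement 1. For $0<\rho<1$ the sequences $a_k=1$ and $b_k=\rho^k$ lie in every $\TT_N^+$. The cubic Jensen polynomials of their convolution are proportional to $(1+x)^3-\rho^{m+1}(1+\rho x)^3$, and they have nonreal roots at every shift $m\geq0$. Banerjee, Bringmann and Kane ask under what conditions Tur\'an inequalities valid for large shifts pass to a convolution. The example shows that some condition is needed. Theorem 9 gives a sufficient one at every order, and we do not claim that it is necessary.

\section{Dirichlet random walks}
Let $(X_1,\ldots,X_n)$ have the Dirichlet law $\mathcal D(q_1,\ldots,q_n)$, and put $Q=q_1+\cdots+q_n$. For a density $g$ on $\R^d$ and $q>0$, define on $\R^{1+d}$
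$$\hat g_q(y,x)=y^{q-d-1}g(x/y)\,\mathbf 1_{y>0}.$$
Densities are identified with their continuous versions when these exist.

\st{Theorem 11.} Let $N\geq3$.
\begin{enumerate}
\item Let $v_1,\ldots,v_n$ span $\R^d$ affinely. If $q_j\geq N-1$ for all $j$, then the density of $X_1v_1+\cdots+X_nv_n$ belongs to $\HH_N(\R^d)$. For $n=d+1$ the condition on the $q_j$ is also necessary.
\item Let $V_1,\ldots,V_n$ be independent, and independent of the weights, with densities $g_j$ such that $(\hat g_j)_{q_j}\in\HH_N(\R^{1+d})$. Then the density $g$ of $W=X_1V_1+\cdots+X_nV_n$ satisfies $\hat g_Q\in\HH_N(\R^{1+d})$. In particular $g\in\HH_N(\R^d)$.
\end{enumerate}

\st{Proof.} The Dirichlet density on $\R^{n-1}$ is a product of functions $\ell_+^{q_j-1}$ with $\ell$ affine. Proposition 6 and Theorem 1 give the first assertion. If $n=d+1$, the density of the walk is itself such a product. It is not continuous if some $q_j\leq1$. Otherwise, restrict it to a line crossing the interior of the $j$th facet and rescale at the crossing point. The limit is a multiple of $u_+^{q_j-1}$, so Proposition 6 forces $q_j\geq N-1$.

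For Statement 2, let $Y_j$ be independent gamma variables of shapes $q_j$, independent of the $V_j$, with sum $S$. We may take $X_j=Y_j/S$, and then $S$ is gamma of shape $Q$ and independent of $W$. The density of $(Y_j,Y_jV_j)$ is $e^{-y}(\hat g_j)_{q_j}/\Gamma(q_j)$. The sum of these vectors is $(S,SW)$, whose density is $e^{-y}\hat g_Q/\Gamma(Q)$. Apply Theorem 1, multiply by $e^y$ and restrict to $y=1$. $\square$

\st{Example.} The hyperuniform density of type $k$ is proportional to $(1-\|x\|^2)_+^{(k-d)/2-1}$. Here $\hat g_q$ is proportional to $y_+^{q+1-k}(y^2-\|x\|^2)_+^{(k-d)/2-1}$. By Proposition 6, a Dirichlet walk with hyperuniform steps of types $k_j\geq d+2N-2$ and parameters $q_j\geq k_j+N-3$ has a density which is hyperbolic of order $N$, whatever the number of steps.

\vspace{4mm}\noindent Now consider the walk $W_{n,d}=X_1\Theta_1+\cdots+X_n\Theta_n$ of Letac and Piccioni, where the $\Theta_j$ are uniform on the unit sphere of $\R^d$, independent of each other and of the weights. For $n>d\geq2$, the first part of Theorem 11 applies to its conditional law given the directions. Theorem 11 says nothing about the unconditional density, since the steps are singular. The discrete theory, however, applies to its moments. We write $(a)_k=\Gamma(a+k)/\Gamma(a)$.

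\st{Theorem 12.} Let $N\geq2$. If $q_j\geq d+2N-4$ for all $j$, then the sequence
$$m_k=\frac{(Q)_{2k}}{4^k\,k!\,(d/2)_k}\ \E\big(\|W_{n,d}\|^{2k}\big),\qquad k\geq0,$$
belongs to $\TT_N$.

\st{Proof.} Letac and Piccioni (2014, Theorem 1) prove that for $\|y\|<1$
$$\E\big((1+\langle y,W_{n,d}\rangle)^{-Q}\big)=\prod_{j=1}^n{}_2F_1\Big(\frac{q_j}2,\frac{q_j+1}2;\frac d2;\|y\|^2\Big).$$
By rotation invariance the left side is $\sum m_k\|y\|^{2k}$. By Theorem 9 and Lemma 10, it is enough to show that for $q\geq d+2N-4$
$$\Big(\frac{((q+1)/2)_k}{k!}\Big)\in\TT_N,\qquad\Big(\frac{(q/2)_k}{(d/2)_k}\Big)\in\TT_N^+ .$$
The polynomial $_2F_1(-M,b;c;x)$ is proportional to $P_M^{(c-1,\,b-c-M)}(1-2x)$. By (O) it is real-rooted when $c>0$ and $b-c\geq M-2$.

For $m\geq0$, the Jensen polynomial of $(b)_k/(c)_k$ is proportional to $_2F_1(-N,b+m;c+m;-x)$, and both sequences have $b-c\geq N-2$. For $m=M-N$ with $0\leq M<N$, the Jensen polynomial of $(b)_k/k!$ is proportional to $x^{N-M}\,{}_2F_1(-M,b;N-M+1;-x)$. It is real-rooted because $b=(q+1)/2\geq N-1$. $\square$

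\section{Limits and random matrices}
Since Theorem 1 loses nothing with the dimension, it gives information on limit laws.

\st{Proposition 13.} Let $N\geq3$, and let probability densities $h_n\in\HH_N(\R)$ converge weakly to a law $\mu$ whose support is unbounded on both sides. Then $\mu$ has a density in $\HH_N(\R)$.

\st{Proof.} The law $\mu$ is log-concave with support $\R$, so it has a bounded continuous density $h$. By Theorem 1 we have $h_n*\gamma_t\in\HH_N(\R)$. These functions converge locally uniformly to $h*\gamma_t$, which in turn converges to $h$ as $t\to0$. $\square$

\st{Corollary 14.} Let $\beta\geq1$ and $3\leq N\leq\beta+2$. Consider the Gaussian $\beta$-ensemble, with density proportional to
$$\prod_{i<j}(\lambda_j-\lambda_i)_+^{\beta}\ \prod_ie^{-\lambda_i^2/2}.$$
The joint density of any set of the ordered eigenvalues $\lambda_i$, or of any set of consecutive gaps, is hyperbolic of order $N$. So is the Tracy--Widom density of parameter $\beta$.

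\st{Proof.} The first assertion follows from Proposition 6 and Theorem 1. After an affine normalization, the largest eigenvalue converges to the Tracy--Widom law, whose support is unbounded on both sides (Ram\'\i rez, Rider and Vir\'ag (2011)). Proposition 13 concludes. $\square$

\vspace{4mm}\noindent The log-concavity of these laws is due to Baslingker, Krishnapur and Madiman (2024), and the proof above is theirs with Theorem 1 in place of Pr\'ekopa's theorem. For $\beta=1,2,4$ the Tracy--Widom density is smooth. Proposition 5 then shows that its derivative of order $j$ changes sign exactly $j$ times for all $j\leq\beta+1$. In particular each of these three densities has exactly two inflection points.

\section{References}
\newcommand{\rf}[1]{\par\vspace{3mm}\noindent\textsc{#1}}

\rf{Anari, N., Oveis Gharan, S. and Vinzant, C.} (2021) `Log-concave polynomials, I.' \textit{Duke Math. J.} \textbf{170}: 3459-3504.

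\rf{Banerjee, K., Bringmann, K. and Kane, B.} (2025) `A generic approach to proving Tur\'an-type inequalities for sequences that admit exact formulas, with an application to unimodal sequences.' arXiv:2505.15236.

\rf{Baslingker, J., Krishnapur, M. and Madiman, M.} (2024) `Log-concavity in one-dimensional Coulomb gases and related ensembles.' arXiv:2412.15116.

\rf{Borcea, J. and Br\"and\'en, P.} (2009) `The Lee--Yang and P\'olya--Schur programs. I.' \textit{Invent. Math.} \textbf{177}: 541-569.

\rf{Br\"and\'en, P. and Huh, J.} (2020) `Lorentzian polynomials.' \textit{Ann. of Math.} \textbf{192}: 821-891.

\rf{Chudnovsky, M. and Seymour, P.} (2007) `The roots of the independence polynomial of a clawfree graph.' \textit{J. Combin. Theory B} \textbf{97}: 350-357.

\rf{G\aa rding, L.} (1959) `An inequality for hyperbolic polynomials.' \textit{J. Math. Mech.} \textbf{8}: 957-965.

\rf{Griffin, M., Ono, K., Rolen, L. and Zagier, D.} (2019) `Jensen polynomials for the Riemann zeta function and other sequences.' \textit{Proc. Natl. Acad. Sci. USA} \textbf{116}: 11103-11110.

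\rf{Gurvits, L.} (2009) `On multivariate Newton-like inequalities.' In \textit{Advances in Combinatorial Mathematics}, Springer, 61-78.

\rf{Hoggar, S.G.} (1974) `Chromatic polynomials and logarithmic concavity.' \textit{J. Combin. Theory B} \textbf{16}: 248-254.

\rf{Karlin, S.} (1968) \textit{Total Positivity.} Stanford University Press.

\rf{Kwa\'snicki, M.} (2020) `A new class of bell-shaped functions.' \textit{Trans. Amer. Math. Soc.} \textbf{373}: 2255-2280.

\rf{Le Ca\"er, G.} (2010) `A Pearson random walk with steps of uniform orientation and Dirichlet distributed lengths.' \textit{J. Stat. Phys.} \textbf{140}: 728-751.

\rf{Letac, G. and Piccioni, M.} (2014) `Dirichlet random walks.' \textit{J. Appl. Probab.} \textbf{51}: 1081-1099. We use the numbering of the arXiv version of October 2013.

\rf{Liggett, T.M.} (1997) `Ultra logconcave sequences and negative dependence.' \textit{J. Combin. Theory A} \textbf{79}: 315-325.

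\rf{Lov\'asz, L. and Simonovits, M.} (1993) `Random walks in a convex body and an improved volume algorithm.' \textit{Random Structures Algorithms} \textbf{4}: 359-412.

\rf{Nesterov, Yu. and Nemirovskii, A.} (1994) \textit{Interior-Point Polynomial Algorithms in Convex Programming.} SIAM.

\rf{Pr\'ekopa, A.} (1973) `On logarithmic concave measures and functions.' \textit{Acta Sci. Math. (Szeged)} \textbf{34}: 335-343.

\rf{Rahman, Q.I. and Schmeisser, G.} (2002) \textit{Analytic Theory of Polynomials.} Oxford University Press.

\rf{Ram\'\i rez, J., Rider, B. and Vir\'ag, B.} (2011) `Beta ensembles, stochastic Airy spectrum, and a diffusion.' \textit{J. Amer. Math. Soc.} \textbf{24}: 919-944.

\rf{Szeg\H o, G.} (1975) \textit{Orthogonal Polynomials,} 4th edition. American Mathematical Society.

\rf{Tietze, H.} (1928) `\"Uber Konvexheit im kleinen und im gro\ss en und \"uber gewisse den Punkten einer Menge zugeordnete Dimensionszahlen.' \textit{Math. Z.} \textbf{28}: 697-707.

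\rf{Walkup, D.W.} (1976) `P\'olya sequences, binomial convolution and the union of random sets.' \textit{J. Appl. Probab.} \textbf{13}: 76-85.

\end{document}
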